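# Every sheared Boltzmann gas with hard potentials becomes a hot Maxwellian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of homoenergetic solutions of the Boltzmann equation with hard potentials in the three shear-dominated flows, including uniform shear flow of hard spheres. For every shear rate and every entropy solution, the rescaled velocity distribution converges to a Maxwellian, and the temperature follows the law predicted by James, Nota and Velázquez. No angular cutoff is required. This was previously known only for data close to a Maxwellian, at high temperature or small shear.

## 1. The problem and the result

### 1.1 Setting

Let $L_0$ be a real $3\times3$ matrix with $\det(I+tL_0)>0$ for $t\ge0$. Put $L(t)=L_0(I+tL_0)^{-1}$ and $\rho(t)=\rho_0/\det(I+tL_0)$, with $\rho_0>0$. The function $\rho(t)\,g(t,\xi-L(t)x)$ solves the Boltzmann equation in $(t,x,\xi)$ exactly when the probability density $g(t,w)$ solves

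$$\partial_t g=\operatorname{div}_w(L(t)w\,g)+\rho(t)\,Q(g,g).\tag{1}$$

These are the homoenergetic solutions of Galkin and Truesdell. The shear-dominated flows in the classification of [JNV] are those for which $L_0$ has a nontrivial Jordan block at $0$. With $|\cdot|$ the Hilbert–Schmidt norm, they are:

- **I. Simple shear:** $L_0^2=0\ne L_0$. Put $K=|L_0|$.
- **II. Shear with decaying dilatation:** $L_0=N_0+\lambda_0P_0$, where $N_0^2=0\neq N_0$, $P_0$ is a rank-one projection, $N_0P_0=P_0N_0=0$ and $\lambda_0>0$. Put $K=|N_0|$.
- **III. Combined orthogonal shear:** $L_0^3=0\ne L_0^2$. Put $K=|L_0^2|$.

For a collision write $u=v-v_*$, $\hat u=u/|u|$, $V=(v+v_*)/2$, and

$$v'=v-\zeta,\qquad v'_*=v_*+\zeta,\qquad \zeta=\tfrac12(u-|u|\sigma),\qquad \cos\theta=\hat u\cdot\sigma,\quad\sigma\in S^2.$$

The collision kernel is $B=|u|^\gamma b(\cos\theta)$ with $b\ge0$. After the usual symmetrization, $b$ is supported in $\theta\le\pi/2$. We assume only

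$$0<\gamma\le1,\qquad 0<\beta:=\int_{S^2}b\,\sin^2(\theta/2)\,d\sigma<\infty.\tag{2}$$

This covers hard spheres and all hard inverse power laws. For a probability measure $\mu$, set

$$\langle Q(\mu),\varphi\rangle=\iint a_\varphi(v,v_*)\,d\mu\,d\mu_*,\qquad a_\varphi(v,v_*)=|u|^\gamma\int b\,[\varphi(v')-\varphi(v)]\,d\sigma,$$

integrating first in the azimuth. We have $|\zeta|=|u|\sin(\theta/2)$, and the azimuthal mean of $\zeta$ is $u\sin^2(\theta/2)$. Hence, for $\varphi\in C^2$, the function $a_\varphi$ is continuous and

$$|a_\varphi|\le C|u|^{1+\gamma}|\nabla\varphi(v)|+C|u|^{2+\gamma}\sup_{|\xi|\le|v|+|v_*|}|\nabla^2\varphi(\xi)|.\tag{3}$$

For a density $f$ write $F=ff_*$ and $F'=f'f'_*$. The entropy production is

$$D(f)=\frac14\iiint B\,(F'-F)\log\frac{F'}F .$$

**Definition.** An *entropy solution* of (1) is a family $(g_t)_{t>0}$ of probability densities with finite entropy such that:

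- (a) all moments are locally bounded on $(0,\infty)$;
- (b) for smooth $\varphi$ with polynomially bounded derivatives up to order two, $\int\varphi g_t$ is $C^1$ in $t$, with derivative $-\int Lw\cdot\nabla\varphi\,g_t+\rho\langle Q(g_t),\varphi\rangle$;
- (c) for $0<s<t$, $\ \int g_t\log g_t+\int_s^t\rho D(g)\le\int g_s\log g_s+\int_s^t\operatorname{tr}L$.

With angular cutoff, these are the standard properties of the solution issued from a datum of finite energy and entropy. Property (a) reflects the instantaneous creation of moments for hard potentials. For the Cauchy theory, with and without cutoff, see [C], [JNV, §3] and [K]; our proofs do not use it. Non-cutoff solutions are usually constructed as weak limits of cutoff solutions, and §7 shows that the result holds for these limits too, without any need to verify (c) for them.

Let $M=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $\Delta\varphi=\varphi'+\varphi'_*-\varphi-\varphi_*$. The Chapman–Enskog shear viscosity at unit temperature is

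$$\nu=\sup_{\varphi\in L^2(M)}\Big\{2\int v_1v_2\,\varphi\,M-\mathcal E(\varphi)\Big\}\in(0,\infty),\qquad \mathcal E(\varphi)=\frac14\iiint BMM_*|\Delta\varphi|^2 .$$

We write $H(f|M)=\int f\log(f/M)$, $\langle v\rangle=(1+|v|^2)^{1/2}$ and $\|f\|_{L^1_r}=\int|f|\langle v\rangle^r$.

### 1.2 Previous results

James, Nota and Velázquez [JNV] predicted by a formal Hilbert expansion that, for $\gamma>0$, flows I–III have solutions asymptotic to Maxwellians with an explicit growing temperature.

Kepka [K] proved this prediction for initial data that are sufficiently close to a Maxwellian **and** sufficiently hot. He treats cutoff kernels, and non-cutoff kernels with $0<\gamma<1$ and angular singularity of order $2s<1$. Duan and Liu [DL] obtained a higher-order expansion for uniform shear flow, for cutoff kernels, small shear rate and suitably prepared data.

These are also the results on sheared hard potentials listed in the November 2026 account [LPZ]. To my knowledge it has remained open whether general solutions behave in this way, even for hard spheres in simple shear. For soft potentials, formal analysis predicts non-Maxwellian behaviour [NV].

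### 1.3 Main theorem

Let $\bar w(t)$ be the mean of $g_t$ and $\Theta(t)=\frac13\int|w-\bar w|^2g_t$ its temperature. Set

$$f(v)=\Theta^{3/2}g_t(\bar w+\Theta^{1/2}v),\qquad \tau=\int_0^t|L(s)|\,ds .$$

Thus $\tau\sim Kt$ in cases I and II, and $\tau\sim Kt^2/2$ in case III.

**Theorem 1.** *Assume (2), and let $L_0$ be of type I, II or III. For every entropy solution of (1), as $t\to\infty$,*

$$\Theta(t)^{\gamma/2}\sim\frac{\gamma\nu K^2}{\rho_0}\times\begin{cases}t/3&\text{in case I},\\ \lambda_0t^2/(6+\gamma)&\text{in case II},\\ t^3/9&\text{in case III}.\end{cases}$$

*For all $\delta>0$ and $r\ge0$,*

$$H(f|M)=O(\tau^{-2+\delta}),\qquad \|f-M\|_{L^1_r}=O(\tau^{-1+\delta}).\tag{4}$$

*In mean square the rate is exactly $\tau^{-1}$. That is, viewing $f$ as a function of $\tau$, for large $\tau$,*

$$\frac c{\tau^2}\le\frac1\tau\int_\tau^{2\tau}\|f(s)-M\|_{L^1_2}^2\,ds\le\frac C{\tau^2}.\tag{5}$$

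What is new is the removal of every assumption of smallness, high temperature, smoothness and closeness to equilibrium. The constants in (4) and (5) may depend on the solution and are not explicit. For their perturbative data, [K] and [DL] give finer expansions in stronger norms.

### 1.4 Method

We use the idea of Mischler and Mouhot [MM, §6.2] for weakly inelastic hard spheres. One rescales so that the equation is a perturbation of the elastic homogeneous equation, and then separates the energy from all other directions. Entropy production controls the other directions, even far from equilibrium, and the energy obeys an approximately closed scalar equation.

In [MM] the small parameter is chosen according to the datum. Here it is the ratio of shear rate to collision frequency, which is determined by the solution and may be large. Two further ingredients deal with this.

- The cold state is unstable under shear (§3). This gives a lower bound on the temperature, and hence uniform moment bounds.
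- An entropy production inequality holds under moment bounds alone (§4). It replaces Villani's inequality [V], used in [MM], which requires smoothness and a pointwise lower bound.

## 2. Reduction and moments

Put $w_c=(|L|/\rho)^{1/\gamma}$ and $G(\tau,v)=w_c^3\,g_t(\bar w+w_cv)$. Since $\bar w'=-L\bar w$, the density $G$ is a centred entropy solution of

$$\partial_\tau G=\operatorname{div}(A(\tau)v\,G)+Q(G,G),\qquad A=\frac{L+(w_c'/w_c)I}{|L|}.\tag{6}$$

In the three cases, $L$ equals $L_0$, $\ N_0+\frac{\lambda_0}{1+\lambda_0t}P_0$ and $L_0-tL_0^2$, while $\rho$ equals $\rho_0$, $\ \rho_0/(1+\lambda_0t)$ and $\rho_0$. So $A$ converges to a nilpotent matrix of rank one and norm one. In suitable orthonormal coordinates,

$$A(\tau)\to E,\quad Ev=v_2e_1,\qquad \tau\operatorname{tr}A(\tau)\to\kappa,\tag{7}$$

where $\kappa=0$, $\ 1+3/\gamma$ and $3/(2\gamma)$ respectively.

Let $T=\frac13\int|v|^2G$, so that $f(v)=T^{3/2}G(\sqrt T\,v)$. Let

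$$\eta=T^{\gamma/2}=\rho\,\Theta^{\gamma/2}/|L|.$$

The three temperature laws are equivalent to

$$\lim_{\tau\to\infty}\frac{\eta(\tau)}\tau=\frac{\gamma\nu}{3+\gamma\kappa}.\tag{8}$$

From now on we use only (6) and (7), with $A$ continuous and $\kappa\ge0$, and we take $\tau\ge1$. Testing (6) with $|v|^2$ gives

$$(\log\eta)'=-\frac\gamma3\int v\cdot Av\,f,\qquad\text{so}\qquad|(\log\eta)'|\le C.\tag{9}$$

**Lemma 2.** *For every $p\geq0$, $\ m_p:=\int|v|^pG\le C_p(1+T)^{p/2}$.*

*Proof.* This is Povzner's argument. It suffices to treat even $p\ge4$. With $\phi$ the azimuth,

$$|v'|^2=|v|^2\cos^2\tfrac\theta2+|v_*|^2\sin^2\tfrac\theta2+|v\times v_*|\sin\theta\cos\phi,$$

and $|v'_*|^2=|v|^2+|v_*|^2-|v'|^2$. Expand the $(p/2)$-th powers and average in $\phi$, which removes the odd powers of $\cos\phi$. This gives

$$\int b\,\Delta(|\cdot|^p)\,d\sigma\le-c(|v|^p+|v_*|^p)+C(|v|^2|v_*|^{p-2}+|v|^{p-2}|v_*|^2).$$

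Use $\big||v|^\gamma-|v_*|^\gamma\big|\le|u|^\gamma\le|v|^\gamma+|v_*|^\gamma$ and Young's inequality to get

$$m_p'\le Cm_p(1+m_\gamma)-c\,m_{p+\gamma}.$$

Now $m_{p+\gamma}\ge m_p^{1+\gamma/p}$, $\ m_\gamma\le(3T)^{\gamma/2}$ and $|T'|\le CT$. Hence $X=m_p(1+T)^{-p/2}$ satisfies $X'\le(1+T)^{\gamma/2}X(C-cX^{\gamma/p})$, so it is bounded. ∎

## 3. A lower bound on the temperature

In a cold gas, a fast particle hitting a slow one produces two moving particles, and the shear accelerates both. The next lemma turns this cascade into a growing observable.

**Lemma 3.** *There are $c,\vartheta>0$ and a smooth $\psi$ with the following properties. It has bounded first and second derivatives, $0\le\psi\le C|v|$, and $\psi>0$ when $|v_2|$ is large. Moreover,*

$$-\int Av\cdot\nabla\psi\,d\mu+\langle Q(\mu),\psi\rangle\ge c\int\psi\,d\mu$$

*whenever $|A-E|\le\vartheta$ and $\mu$ is a probability measure with $\int|v|^3d\mu\le\vartheta$.*

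*Proof.* The dilation $v=\lambda^{1/\gamma}z$ leaves the drift unchanged and multiplies $Q$ by $\lambda$. It therefore suffices to prove the statement in the variable $z$, with $\lambda Q$ in place of $Q$, for one $\lambda>0$.

**Step 1: a shear-invariant seminorm.** Let $y(z)=(z_2^2+\epsilon^2z_3^2)^{1/2}$, with $0<\epsilon\le1$ to be chosen. It is convex and 1-Lipschitz, and $Ez\cdot\nabla y=0$. For $\theta_0>0$, $\omega\in S^2$ and $x\ge0$, define the continuous functions

$$R(\omega,x)=\int_{\theta\ge\theta_0}b(\omega\cdot\sigma)\Big(y\big(\tfrac{\omega-\sigma}2\big)-3x\Big)_+d\sigma,\qquad J(z)=R(\hat z,1/|z|)-\beta\,y(\hat z).$$

Let $U=\{y\ge1/2\}$. We claim that, for suitable $\epsilon,\theta_0,c_1>0$,

$$\Omega:=\{z\in U:J(z)\le c_1\}\quad\text{is compact and disjoint from }\{z_2=0\}.\tag{10}$$

Fix $\theta_1>0$ with $\int_{\theta\ge\theta_1}b\,d\sigma>0$. By compactness of $S^2$, there are $c_0,x_0>0$ such that

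$$\int_{\theta\ge\theta_1}b\,\big(\tfrac12|\omega_2-\sigma_2|-3x\big)_+d\sigma\ge2c_0\qquad(\omega\in S^2,\ x\le x_0).$$

Take $\epsilon=\min(1,c_0/\beta,x_0/2)$. If $z\in U$ and $z_2=0$, then $1/|z|\le2\epsilon\le x_0$ and $\beta y(\hat z)\le c_0$. Hence $J(z)\ge c_0$ at such points, for any $\theta_0\le\theta_1$.

Next fix $\omega$ and $\theta\in(0,\pi/2]$. The points $(\omega-\sigma)/2$ form a circle with centre $\omega\sin^2(\theta/2)$, in a plane that misses the origin. This circle spans $\mathbb R^3$, so its image under $z\mapsto(z_2,\epsilon z_3)$ is not contained in a half-line. By the strict triangle inequality, the mean of $y$ on the circle exceeds $y(\omega)\sin^2(\theta/2)$.

Consequently the open sets $\{\omega:R(\omega,0)>\beta y(\omega)\}$ increase to $S^2$ as $\theta_0\downarrow0$. By compactness, one of them equals $S^2$. For such a $\theta_0\le\theta_1$ we have $\liminf_{|z|\to\infty}J(z)>0$. So (10) holds for small $c_1$.

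**Step 2: a corrector.** There is $m\in C_c^\infty(\mathbb R^3)$ with

$$-Ez\cdot\nabla m+|z|^{1+\gamma}J(z)\ge\tfrac{c_1}2|z|^{1+\gamma}\qquad\text{on }U.\tag{11}$$

Indeed, take $m=-\alpha_1(z_1)\alpha_2(z_2,z_3)$, so that $-Ez\cdot\nabla m=\alpha_1'\,z_2\alpha_2$. By (10), we can choose $\alpha_2\in C_c^\infty$ with $0\le z_2\alpha_2\le1$ everywhere and $z_2\alpha_2=1$ on $\Omega$. Choose $\alpha_1\in C_c^\infty$ with $\alpha_1'\ge-c_1/8$ everywhere and $\alpha_1'(z_1)\ge(c_1+\beta)|z|^{1+\gamma}$ on $\Omega$. Since $J\ge-\beta$ and $|z|^{1+\gamma}\ge1/4$ on $U$, (11) follows.

**Step 3: the observable.** Let $\chi$ be smooth and convex, with $\chi=0$ on $(-\infty,0]$ and $\chi'=1$ on $[1,\infty)$. Then $0\le\chi'\le1$ and $\chi(x)\ge(x-1)_+$. For $\lambda$ so small that $\lambda\|m\|_{C^1}\le1/4$, put

$$Y=y-1+\lambda m,\qquad\psi=\chi(Y).$$

We have $\{Y>0\}\subset\{y>3/4\}$, so $\psi$ is smooth with bounded derivatives and vanishes for $|z|\le3/4$. It is positive for large $|z_2|$. By convexity, $\psi\le Y\chi'(Y)\le|z|\chi'(Y)$.

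If $Y(z)\le0$, then $a_\psi(z,\cdot)\ge0$. So the quantity to be bounded below is at least $\int_{Y>0}\Xi\,d\mu$, where, for small $\vartheta$,

$$\Xi(z)=-Az\cdot\nabla\psi+\lambda\int a_\psi(z,z_*)\,d\mu_*+\lambda\int_{|z_*|\le\vartheta^{1/4}}a_\psi(z_*,z)\,d\mu_* .$$

Below, $o(1)$ denotes a quantity tending to $0$ as $\vartheta\to0$, uniformly in $z\in U$, $A$ and $\mu$, with $\lambda$ fixed.

*First term.* It is at least $\lambda\chi'(Y)\big[-Ez\cdot\nabla m-o(1)|z|^{1+\gamma}\big]$.

*Second term.* Put $u=z-z_*$. Convexity of $\chi$ and of $y$ gives

$$a_\psi(z,z_*)\ge\chi'(Y(z))\big[-\beta|u|^\gamma\,\nabla y(z)\cdot u+\lambda a_m(z,z_*)\big].$$

Here $\nabla y(z)\cdot u\le y(z)+|z_*|$. Since $|z'-z_*|\ge|u|/\sqrt2$ and $m$ has compact support, $a_m(z,z_*)$ vanishes unless $|u|\le C\langle z_*\rangle$. So (3) gives $|a_m|\le C_m\langle z_*\rangle^3$. The second term is therefore at least

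$$\lambda\chi'(Y)\big[-(\beta y(\hat z)+o(1))|z|^{1+\gamma}-2\lambda C_m\big].$$

*Third term.* For $|z_*|\le1/4$ we have $\psi(z_*)=0$ and $\psi(z_*+\zeta)\ge(y(\zeta)-3)_+$. Hence

$$a_\psi(z_*,z)\ge|u|^{1+\gamma}R(\hat u,1/|u|).$$

The function $R$ is uniformly continuous on $S^2\times[0,4]$, and $\mu(|z_*|>\vartheta^{1/4})\le\vartheta^{1/4}$. So the third term is at least $\lambda|z|^{1+\gamma}(R(\hat z,1/|z|)-o(1))$. The term is nonnegative, so this bound remains valid after multiplication by $\chi'(Y)\in[0,1]$.

Adding the three bounds and using (11),

$$\Xi\ge\lambda\chi'(Y)\big[(\tfrac{c_1}2-o(1))|z|^{1+\gamma}-2\lambda C_m\big].$$

Choose $\lambda$ with $2\lambda C_m\le c_1/16$, and then $\vartheta$ small. We obtain $\Xi\ge\frac{\lambda c_1}8\chi'(Y)|z|^{1+\gamma}\ge c\psi$. ∎

We also need a version of Carleman's spreading argument.

**Lemma 4.** *Let $(\mu_s)_{|s|<1}$ be a weakly continuous family of probability measures with bounded fourth moments. Suppose it solves (6) against $C_c^\infty$ test functions, for some continuous $A$. If $\mu_0$ is not a Dirac mass, then $v_2$ is unbounded on $Z=\operatorname{supp}\mu_0$.*

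*Proof.* Let $0\le\varphi\in C_c^\infty(\mathbb R^3\setminus Z)$. The $C^1$ function $\int\varphi\,d\mu_s$ is minimal at $s=0$, so $\iint a_\varphi\,d\mu_0\,d\mu_0=0$. On $Z\times Z$ the function $a_\varphi$ is continuous and nonnegative, so it vanishes there.

Fix $\theta_*\in(0,\pi/2]$ in the support of the measure $b\sin\theta\,d\theta$. We have shown that $v,v_*\in Z$ implies $v',v'_*\in Z$ whenever $\sigma$ makes the angle $\theta_*$ with $\hat u$. Any two points of $S^2$ are joined by finitely many steps of angle $\theta_*$. So $Z$ contains the whole sphere with diameter $[v,v_*]$.

Suppose $Z$ contains the sphere with centre $a$ and radius $r$. For orthogonal unit vectors $\omega,\omega'$, the point $a+r(\omega+\omega')$ lies on the sphere with diameter $[a+r\omega,a+r\omega']$. So $Z$ contains the concentric sphere of radius $\sqrt2\,r$. Iterating proves the lemma. ∎

**Proposition 5.** *We have $\eta_0:=\inf_{\tau\ge1}\eta>0$. Consequently, by Lemma 2, every moment of $f$ is bounded for $\tau\ge1$.*

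*Proof.* Let $I(\tau)=\int\psi G$. Then $0<I\le C\sqrt T$, the positivity coming from Lemma 4. By Lemma 2, $m_3\le(m_2m_4)^{1/2}\le C\sqrt T$ when $T\le1$. Lemma 3 therefore gives $T_0\in(0,1)$ and $\tau_0$ such that

$$I'(\tau)>0\quad\text{whenever }\tau\ge\tau_0\text{ and }T(\tau)\le T_0.$$

Suppose $\liminf T=0$. The positive continuous function $\tilde I=I+(T-1)_+$ then has lower limit $0$. So there are $\tau_n\to\infty$ with

$$\tilde I(\tau_n)=\min_{[\tau_0,\tau_n]}\tilde I\to0.$$

For large $n$ we have $T(\tau_n)\le2$. Also $T(\tau_n)>T_0$, since otherwise $\tilde I=I$ near $\tau_n$ and $I'(\tau_n)>0$, contradicting minimality.

By (9) and Lemma 2, all moments of $G(\tau_n+s)$ are bounded for $|s|\le1$. By (3) and the Arzelà–Ascoli theorem, a subsequence converges to a family $\mu_s$ as in Lemma 4, with $A=E$. The measure $\mu_0$ is centred and has temperature at least $T_0$, so it is not a Dirac mass. But $\int\psi\,d\mu_0=0$, so $v_2$ is bounded on its support. This contradicts Lemma 4. ∎

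## 4. Entropy production under moment bounds

Call a probability density *normalized* if it has mean $0$ and temperature $1$. For such $f$ put

$$k=\sqrt f-\sqrt M,\qquad h=\|k\|_{L^2}.$$

Recall that $h^2\le H(f|M)$ and $h^2\le\|f-M\|_{L^1}$. By Cauchy–Schwarz and Hölder,

$$\|f-M\|_{L^1_r}\le Ch,\qquad\int k^2\langle v\rangle^2\le Ch^{2-2/n},\tag{12}$$

with constants depending on the moments of order $2r$ and $2n$ respectively.

Let $\Pi$ denote the average of a function of $(v,v_*)$ over $\hat u\in S^2$, with $V$ and $|u|$ fixed. It is an orthogonal projection in $L^2(\mathbb R^6)$ and a contraction in $L^1$.

The operator $\Lambda\Phi(\omega)=\int b(\omega\cdot\sigma)(\Phi(\omega)-\Phi(\sigma))\,d\sigma$ acts on spherical harmonics of degree $l$ as multiplication by

$$\lambda_l=\int b\,(1-P_l(\cos\theta))\,d\sigma\le\beta\,l(l+1),$$

where $P_l$ is the Legendre polynomial. We have $\lambda_l>0$ for $l\ge1$, and $\liminf\lambda_l>0$ by Fatou's lemma. Hence

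$$\iiint B\,|\Phi'-\Phi|^2\ge c\iint|u|^\gamma|(1-\Pi)\Phi|^2.\tag{13}$$

Together with $(x-y)\log(x/y)\ge4(\sqrt x-\sqrt y)^2$, this gives

$$D(f)\ge\iiint B\big(\sqrt{F'}-\sqrt F\big)^2\ge c\iint|u|^\gamma\big|(1-\Pi)\sqrt F\big|^2.\tag{14}$$

We use the spectral gap of Baranger and Mouhot [BM], valid when the kinetic factor of the kernel is bounded below at infinity. For the kernel $\mathbf 1_{|u|\ge1}$ it reads

$$\iiint\mathbf 1_{|u|\ge1}MM_*|\Delta j|^2\ge c\,\|j-\mathsf Pj\|_{L^2(M)}^2,\tag{15}$$

where $\mathsf P$ is the orthogonal projection of $L^2(M)$ onto $\operatorname{span}\{1,v_1,v_2,v_3,|v|^2\}$.

**Proposition 6.** *Let $n\ge4$ and $C_0<\infty$. There is $c>0$ such that every normalized $f$ with $\int|v|^{2n}f\le C_0$ satisfies*

$$D(f)\ge c\,h^2,\qquad D(f)\ge c\min\{1,H(f|M)^{n/(n-1)}\}.$$

Step 1 below is in the spirit of Carlen and Carvalho [CC]. The expansion of $\sqrt f$ in Step 2 is familiar from the theory of hydrodynamic limits [S].

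*Proof.* **Step 1: if $D(f_i)\to0$ in this class, then $f_i\to M$ in $L^1$.** Pass to a subsequence converging weakly to a measure $\mu$, which has mean $0$ and temperature $1$. The function $(\Pi\sqrt{F_i})^2$ is $\Pi$-invariant. So (14) and Cauchy–Schwarz give

$$\|\mathbf 1_{|u|\ge r}(F_i-\Pi F_i)\|_{L^1}\to0\qquad\text{for every }r>0.$$

On $\{|u|<r\}$, the operator $\Pi$ changes a Lipschitz test function by $O(r)$. Hence $\mu\otimes\mu$ is $\Pi$-invariant.

It follows that $\hat\mu(\xi)\hat\mu(\xi_*)$ depends only on $\xi+\xi_*$ and $|\xi-\xi_*|$. In particular $\hat\mu(\xi+\xi_*)=\hat\mu(\xi)\hat\mu(\xi_*)$ for $\xi\perp\xi_*$. Differentiating at $\xi_*=0$ shows that $\hat\mu$ is radial. The identity is then Cauchy's functional equation in $|\xi|^2$, so $\mu=M$. Since $(M\otimes M)(|u|\le r)\to0$ as $r\to0$, we get $\|F_i-\Pi F_i\|_{L^1}\to0$.

To obtain strong convergence, let $\Gamma(g)$ be the first marginal of $\Pi(g\otimes g)$, and let $g_{i,r}$ be the first marginal of $\mathbf 1_{|u|\ge r}\Pi F_i$. Then

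$$\limsup_i\|f_i-\Gamma(g_{i,r})\|_{L^1}\le\limsup_i\big(\|f_i-\Gamma(f_i)\|_{L^1}+2\|f_i-g_{i,r}\|_{L^1}\big)\le2(M\otimes M)(|u|\le r).$$

The density $g_{i,r}$ is a mixture of uniform measures on spheres of radius at least $r/2$. Thus $|\hat g_{i,r}(\xi)|\le\min(1,2/(r|\xi|))$. Bobylev's identity states that

$$\widehat{\Gamma(g)}(\xi)=\frac1{4\pi}\int_{S^2}\hat g(\xi^+)\hat g(\xi^-)\,d\sigma,\qquad\xi^\pm=\tfrac12(\xi\pm|\xi|\sigma).$$

Here $|\xi^+||\xi^-|=\frac12|\xi|^2|\hat\xi\times\sigma|$, and $1/|\hat\xi\times\sigma|$ is integrable on $S^2$. Hence $|\widehat{\Gamma(g_{i,r})}|\le C_r\langle\xi\rangle^{-2}$.

For fixed $r$, the sequence $\Gamma(g_{i,r})$ is therefore bounded in $H^{1/4}$. It is also tight, so it is relatively compact in $L^1$. Letting $r\to0$ shows that $(f_i)$ is relatively compact in $L^1$, which proves the claim.

**Step 2: the first inequality.** Put $j=k/\sqrt M$. Then

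$$\sqrt F=\sqrt{MM_*}\,(1+j+j_*)+kk_*,\qquad\|kk_*\|_{L^2(\mathbb R^6)}=h^2.$$

Apply $\mathbf 1_{|u|\ge1}(1-\Pi)$ and use (14) and (15):

$$CD(f)^{1/2}\ge c\|j-\mathsf Pj\|_{L^2(M)}-h^2.$$

For each collision invariant $\chi$, normalization gives $2\int j\chi M=-\int k^2\chi$. So $\|\mathsf Pj\|_{L^2(M)}\le Ch^{3/2}$ by (12). Since $\|j\|_{L^2(M)}=h$, we get $D(f)\ge ch^2$ for $h$ below some $h_0>0$. For $h\ge h_0$, Step 1 bounds $D(f)$ below, and $h^2\le2$.

**Step 3: large values of $f$.** We claim that there is $N>1$ such that, when $h$ is small enough,

$$D(f)\ge c\int_{f>N}f\log f.\tag{16}$$

Choose $\theta_0>0$ so that $b_1=\min(b,1)\mathbf 1_{\theta\ge\theta_0}$ has integral $\beta_1>0$. Let $c_2=\frac14\min_{|v|\le2}M$. The set $\{|v_*|\le2:\ f_*<c_2\}$ has measure at most $h^2/c_2$. So for small $h$ and every $v$, the set

$$S_v=\{v_*:\ |v_*|\le2,\ |v-v_*|\ge1,\ f_*\ge c_2\}$$

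has measure at least $1$.

Fix $v$ and $\theta$, and give $v_*$ Lebesgue measure and the azimuth the uniform law. Then $v'-v$ and $v'_*-v$ are isotropic, with lengths $|u|\sin(\theta/2)$ and $|u|\cos(\theta/2)$. Hence for every $W\ge0$,

$$\iint b_1\,[W(v')+W(v'_*)]\,dv_*\,d\sigma\le C\int W.$$

Take $W=\mathbf 1_{f>N_1}$, whose integral is at most $1/N_1$, and fix $N_1\ge1$ large. Then $F'\le N_1^2$ on a subset of $S_v\times S^2$ of $b_1\,dv_*d\sigma$-measure at least $\beta_1/2$.

On this subset $B\ge b_1$ and $F\ge c_2f(v)$. If $f(v)>N:=(2N_1^2/c_2)^2$, then $F/F'\ge2\sqrt{f(v)}$ there, and

$$(F-F')\log(F/F')\ge\tfrac{c_2}4f(v)\log f(v).$$

Integrating in $v$ proves (16).

**Step 4: the second inequality.** We have $x\log x-x+1\le C(\sqrt x-1)^2(1+\log_+x)$ for $x\ge0$. Apply this with $x=f/M$, noting that $k^2\le f$ where $f>N$:

$$H(f|M)\le C\int k^2\langle v\rangle^2+C\int_{f>N}f\log f.$$

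If $D(f)$ is small enough, then Step 2, (12) and (16) give $H(f|M)\le CD(f)^{1-1/n}$. Otherwise $D(f)\ge c$. ∎

## 5. The shear stress

The space $\mathcal V=\{\varphi\in L^2(M):\mathcal E(\varphi)<\infty\}$ is a Hilbert space for the norm $(\mathcal E(\varphi)+\|\varphi\|^2_{L^2(M)})^{1/2}$. By (13) and (15), $\mathcal E$ is coercive modulo collision invariants, and $v_1v_2$ is orthogonal to these. So there is $\varphi^\circ\in\mathcal V$ with

$$\mathcal E(\varphi^\circ,j)=\int v_1v_2\,j\,M\quad(j\in\mathcal V),\qquad\nu=\mathcal E(\varphi^\circ).\tag{17}$$

The next lemma lets us avoid any regularity theory for $\varphi^\circ$.

**Lemma 7.** *Polynomials are dense in $\mathcal V$.*

*Proof.* With $\Lambda$ acting in the variable $\hat u$,

$$\mathcal E(\varphi)=\tfrac12\iint|u|^\gamma\,|\Lambda^{1/2}(\varphi+\varphi_*)|^2MM_* .$$

Let $O_t\Phi(X)=\mathbb E\,\Phi(e^{-t}X+\sqrt{1-e^{-2t}}Z)$, with $Z$ standard Gaussian, be the Ornstein–Uhlenbeck semigroup on $\mathbb R^6$ or $\mathbb R^3$. On $\mathbb R^6$ it commutes with rotations of $u$. It therefore commutes with $\Lambda^{1/2}$ when $b$ is bounded.

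Since $\gamma\le1$, the function $|u|^{-\gamma}$ is superharmonic on $\mathbb R^3$, so $O_t(|u|^{-\gamma})\le e^{\gamma t}|u|^{-\gamma}$. By Cauchy–Schwarz,

$$|u|^\gamma|O_t\Psi|^2\le e^{\gamma t}\,O_t(|u|^\gamma\Psi^2).$$

Integrating against $MM_*$ gives $\mathcal E(O_t\varphi)\le e^{\gamma t}\mathcal E(\varphi)$ for bounded $b$. Monotone convergence extends this to all $b$. Hence $O_t\varphi\rightharpoonup\varphi$ in $\mathcal V$ as $t\to0$.

For a polynomial $\varphi$ of degree $d$, the bound $\lambda_l\le\beta l(l+1)$ and the Hermite recurrences give

$$\mathcal E(\varphi)\le C\int\langle v\rangle^3|\nabla\varphi|^2M\le C(1+d)^C\|\varphi\|^2_{L^2(M)}.$$

So for any $\varphi\in\mathcal V$ and $t>0$, the Hermite series $O_t\varphi=\sum_d e^{-dt}\varphi_d$ converges in $\mathcal V$. The closure of the polynomials is weakly closed and contains every $O_t\varphi$, so it contains $\varphi$. ∎

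Write $P(f)=\int v_1v_2f$ and $\nu_\varphi=\int v_1v_2\,\varphi\,M$. The following weak-limit argument follows the pattern of [BGL].

**Lemma 8.** *Let $\mathcal F$ be a family of normalized densities on which each moment is bounded. For every $\varepsilon>0$ there are a polynomial $\varphi$ and a constant $C_\varepsilon$ such that $|\nu_\varphi-\nu|\le\varepsilon$ and*

$$|P(f)+\langle Q(f),\varphi\rangle|\le\varepsilon D(f)^{1/2}+C_\varepsilon D(f)\qquad(f\in\mathcal F).$$

*Proof.* By Lemma 7 and (17), choose a polynomial $\varphi$ with $\mathcal E(\varphi-\varphi^\circ)^{1/2}\le\varepsilon/2$ and $|\nu_\varphi-\nu|\le\varepsilon$. Suppose the inequality fails for $f_i\in\mathcal F$ with $C_\varepsilon=i$. Its left side is bounded on $\mathcal F$ and vanishes at $M$. Hence $d_i=D(f_i)^{1/2}$ is positive and tends to $0$.

Let $d\pi=\frac14B\,dv\,dv_*\,d\sigma$. By Proposition 6 and (14), along a subsequence,

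$$k_i/d_i\rightharpoonup j\sqrt M\ \text{ in }L^2,\qquad q_i:=\big(\sqrt{F_i'}-\sqrt{F_i}\big)/d_i\rightharpoonup q\ \text{ in }L^2(\pi),\qquad\|q\|_{L^2(\pi)}\le\tfrac12 .$$

Expand $\sqrt{F_i}$ as in Step 2 of Proposition 6. On each set where $B$ is bounded, the term $k_ik_{i*}$ contributes $O(d_i)$ to $q_i$ in $L^2(\pi)$. Therefore $q=\sqrt{MM_*}\,\Delta j$. In particular $j\in\mathcal V$ and $\mathcal E(j)\le1/4$.

By the moment bounds, $k_i\to0$ in every polynomially weighted $L^2$ space. Thus

$$\frac{P(f_i)}{d_i}=\int v_1v_2\,\frac{k_i}{d_i}\big(\sqrt{f_i}+\sqrt M\big)\to2\int v_1v_2\,j\,M=2\mathcal E(j,\varphi^\circ).$$

By (2), $\int B|\Delta\varphi|^2d\sigma$ grows at most polynomially in $(v,v_*)$. So $(\sqrt{F_i}+\sqrt{F_i'})\Delta\varphi\to2\sqrt{MM_*}\,\Delta\varphi$ strongly in $L^2(\pi)$, and

$$\frac{\langle Q(f_i),\varphi\rangle}{d_i}=-\int q_i\big(\sqrt{F_i}+\sqrt{F_i'}\big)\Delta\varphi\,d\pi\to-2\mathcal E(j,\varphi).$$

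The equality here is the usual symmetrization. It holds for truncated $b$ and passes to the limit because the integral converges absolutely.

We obtain $\varepsilon\le2|\mathcal E(j,\varphi^\circ-\varphi)|\le\varepsilon/2$, a contradiction. ∎

## 6. Proof of Theorem 1

Write $H$, $D$, $h$ and $P$ for the values of these functionals at $f(\tau)$. By Propositions 5 and 6, for every $\delta>0$,

$$\eta\ge\eta_0,\qquad h^2\le CD,\qquad D\ge c_\delta\min(1,H^{1+\delta}).\tag{18}$$

The quantity $S=\frac3\gamma\log\eta-H$ equals $-\int G\log G$ up to a constant, and $D(G)=\eta D$. So the entropy inequality reads

$$S(\tau_2)-S(\tau_1)\ge\int_{\tau_1}^{\tau_2}(\eta D-\operatorname{tr}A).\tag{19}$$

Combining this with (9), (12) and (18),

$$H(\tau_2)-H(\tau_1)\le\int_{\tau_1}^{\tau_2}\Big(-\eta D-\int v\cdot Av\,(f-M)\Big)\le\int_{\tau_1}^{\tau_2}\Big(-\frac{\eta D}2+\frac C\eta\Big).\tag{20}$$

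Let $\alpha=\frac13\int v\cdot Av\,f$, which is $O(|A-E|+h)$. For a polynomial $\varphi$, equation (6) gives

$$\frac d{d\tau}\int\varphi f=-\int(A-\alpha I)v\cdot\nabla\varphi\,f+\eta\langle Q(f),\varphi\rangle.$$

Since $\int v_2\,\partial_1\varphi\,M=\nu_\varphi$, this becomes

$$\frac d{d\tau}\int\varphi f=-\nu_\varphi+\eta\langle Q(f),\varphi\rangle+O_\varphi(|A-E|+h).\tag{21}$$

We use an elementary **comparison principle**. Suppose $W(\tau_2)-W(\tau_1)\le\int_{\tau_1}^{\tau_2}\omega$ for all $\tau_2>\tau_1\ge\tau_0$, with $\omega$ locally integrable and $\omega\le0$ a.e. on $\{W>C_0\}$. Then $W\le C_1:=\max(W(\tau_0),C_0)$. To see this, fix $\tau_2$ and let $\tau_1$ approach the supremum of $\{s\le\tau_2:W(s)\le C_1\}$ from within that set.

**Step 1: $H$ is bounded.** For $\eta_1\ge\eta_0$, let

$$W=H-\tfrac3\gamma\log\min(\eta,\eta_1)=-S+\tfrac3\gamma\log_+(\eta/\eta_1).$$

By (19) and (9), its increments are bounded by the integrals of

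$$\omega=-\eta D+\operatorname{tr}A+C\,\mathbf 1_{\eta>\eta_1},$$

with $C$ independent of $\eta_1$. Where $H\ge1$ we have $D\ge c$. So $\omega\le0$ there, provided $\eta_1$ and $\tau$ are large. Since $W-H$ is bounded, the comparison principle shows that $H$ is bounded.

**Step 2: $\eta\ge c\tau$.** Take $\varphi=v_1v_2$ in (21), so that $\nu_\varphi=1$. Since $Q(M,M)=0$, (3) and (12) give $|\langle Q(f),\varphi\rangle|\le Ch$. By (18), for large $\tau$,

$$\tfrac12\le-P'+C\eta D^{1/2}.$$

Integrate over $[\tau,\tau+8]$ and use $|P|\le3/2$ to get $1\le C\int_\tau^{\tau+8}\eta D^{1/2}$. By (9), $\eta$ varies by a bounded factor on this interval. Cauchy–Schwarz then gives

$$\int_\tau^{\tau+8}\eta D\ge\frac c{\eta(\tau)}.$$

By Step 1, $X=e^{\gamma S/3}$ is comparable to $\eta$. So (19) and (7) yield

$$X(\tau+8)\ge X(\tau)\exp\Big(\frac c{X(\tau)}-\frac C\tau\Big)\ge\Big(1-\frac C\tau\Big)X(\tau)+c .$$

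Fix a large $\tau_0>C$. Choose $c'>0$ with $c'\tau_0\le X(\tau_0)$ and $c'(C+8)\le c$. By induction, $X\ge c'\tau$ at the times $\tau_0+8n$. With (9), this gives $\eta\ge c\tau$ for all $\tau\geq1$.

**Step 3: convergence to the Maxwellian.** By Steps 1 and 2, the last integrand in (20) is at most $-c\tau H^{1+\delta}+C/\tau$. Apply the comparison principle to $W=H-N\tau^{-2/(1+\delta)}$. Where $W>0$, the corresponding $\omega$ is at most $(-cN^{1+\delta}+C+2N)/\tau$, which is negative for large $N$. Hence $H\le N\tau^{-2/(1+\delta)}$ for large $N$. With $h^2\le H$ and (12), this proves (4).

From (20) we also get $\int_\tau^{2\tau}\eta D\le C$. Therefore

$$\int_\tau^{2\tau}(D+h^2)\le\frac C\tau,\qquad\int_\tau^{2\tau}(D^{1/2}+h)\le C.\tag{22}$$

This proves the upper bound in (5).

**Step 4: Newton's law of viscosity.** We claim that, uniformly for $\tau'\in[\tau,2\tau]$,

$$\int_\tau^{\tau'}\Big(P+\frac\nu\eta\Big)\to0\qquad(\tau\to\infty).\tag{23}$$

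Fix $\varepsilon>0$ and take $\varphi$ from Lemma 8. Let $r=\int\varphi(f-M)=O_\varphi(h)$. Integrating by parts and using (9) and (22),

$$\int_\tau^{\tau'}\frac{r'}\eta=\Big[\frac r\eta\Big]_\tau^{\tau'}+\int_\tau^{\tau'}\frac{r\,(\log\eta)'}\eta=O_\varphi(1/\tau).$$

So dividing (21) by $\eta$ and integrating gives

$$\int_\tau^{\tau'}\langle Q(f),\varphi\rangle=\int_\tau^{\tau'}\frac{\nu_\varphi}\eta+o(1).$$

By Lemma 8 and (22), the integral in (23) is at most $C\varepsilon+C\,C_\varepsilon/\tau+o(1)$ in absolute value, with $C$ independent of $\varepsilon$. This proves (23).

**Step 5: the temperature.** By (9),

$$(\log\eta)'=-\tfrac\gamma3(\operatorname{tr}A+P)+O(|A-E|\,h).$$

Put $x(s)=\log\eta(e^s)-s$, which is bounded below by Step 2. From (7), (22) and (23), uniformly for $s'\in[s,s+\log2]$,

$$x(s')-x(s)=\int_s^{s'}\Phi(x)+o(1),\qquad\Phi(x)=\frac{\gamma\nu}3e^{-x}-1-\frac{\gamma\kappa}3 .$$

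The function $\Phi$ is decreasing, and it is Lipschitz on each half-line $[-C,\infty)$. Its unique zero is $x_*=\log\frac{\gamma\nu}{3+\gamma\kappa}$, and $|\Phi(x)|\ge c\min(1,|x-x_*|)$.

By Gronwall's lemma, on $[s,s+\log2]$ the function $x$ stays within $o(1)$ of the solution of $\tilde x'=\Phi(\tilde x)$ with $\tilde x(s)=x(s)$. So $d=|x-x_*|$ satisfies

$$\sup_{[s,s+\log2]}d\le d(s)+o(1),\qquad d(s+\log2)\le d(s)-c\min(1,d(s))+o(1).$$

Hence $d\to0$. This is (8), and the three temperature laws follow.

Finally, (8) and (23) show that $\int_\tau^{2\tau}P$ converges to a negative constant. Since $|P|\le\|f-M\|_{L^1_2}$, Cauchy–Schwarz gives the lower bound in (5). ∎

## 7. Limits of cutoff approximations

**Proposition 9.** *Let $g^n$ be entropy solutions for the angular kernels $\min(b,n)$. Suppose their entropies and moments are bounded uniformly in $n$, locally in $t>0$, and that $g^n_t\rightharpoonup g_t$ weakly in $L^1$ for each $t>0$. Then $g$ satisfies the conclusions of Theorem 1.*

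*Proof.* Properties (a) and (b) pass to the limit. Only these are used in Lemma 2 and §3, so Proposition 5 holds for $g$.

Let $f^n$ be the normalized densities and $D_n$ the entropy production for the kernel $\min(b,n)$. The means and temperatures converge. By (c) and Helly's theorem, along a subsequence, $\bar H(\tau)=\lim H(f^n(\tau)|M)$ exists for every $\tau$. Put $\bar D=\liminf D_n(f^n)$.

Convexity gives $H(f|M)\le\bar H$ and $D(f)\le\bar D$. By Fatou's lemma, (19) holds with $(\bar H,\bar D)$ in place of $(H,D)$. So does (18), by Proposition 6 applied to $f^n$ with the fixed kernel $\min(b,1)$. The estimate of Lemma 8 remains true when $D(f)$ is replaced by the larger quantity $\bar D$. Section 6 therefore applies unchanged to $(\bar H,\bar D)$. ∎

## References

[BM] C. Baranger, C. Mouhot, Explicit spectral gap estimates for the linearized Boltzmann and Landau operators with hard potentials, *Rev. Mat. Iberoam.* 21 (2005); arXiv:math/0607532.

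[BGL] C. Bardos, F. Golse, C. D. Levermore, Fluid dynamic limits of kinetic equations II, *Comm. Pure Appl. Math.* 46 (1993).

[C] C. Cercignani, Existence of homoenergetic affine flows for the Boltzmann equation, *Arch. Ration. Mech. Anal.* 105 (1989).

[CC] E. Carlen, M. C. Carvalho, Strict entropy production bounds and stability of the rate of convergence to equilibrium for the Boltzmann equation, *J. Stat. Phys.* 67 (1992).

[DL] R. Duan, S. Liu, Uniform shear flow via the Boltzmann equation with hard potentials, arXiv:2210.12340.

[JNV] R. D. James, A. Nota, J. J. L. Velázquez, Long-time asymptotics for homoenergetic solutions of the Boltzmann equation: collision-dominated case, *J. Nonlinear Sci.* 29 (2019); arXiv:1808.06941.

[K] B. Kepka, Longtime behavior of homoenergetic solutions in the collision dominated regime for hard potentials, *Pure Appl. Anal.* 6 (2024), 415–454; arXiv:2202.09074.

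[LPZ] S. Liu, H. Peng, J. Zou, Boltzmann equations with dilatation and shear: global well-posedness and stability, arXiv:2611.07340.

[MM] S. Mischler, C. Mouhot, Stability, convergence to self-similarity and elastic limit for the Boltzmann equation for inelastic hard spheres, *Comm. Math. Phys.* 288 (2009).

[NV] A. Nota, J. J. L. Velázquez, Non Maxwellian long-time asymptotics for homoenergetic Boltzmann flows under strong shear, arXiv:2605.27695.

[S] L. Saint-Raymond, *Hydrodynamic Limits of the Boltzmann Equation*, Lecture Notes in Mathematics 1971, Springer, 2009.

[V] C. Villani, Cercignani's conjecture is sometimes true and always almost true, *Comm. Math. Phys.* 234 (2003).
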